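\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\ogw}{\overline{\mathrm{OGW}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bP}{\mathbb P}
\newcommand{\Hh}{\widehat H}
\newcommand{\g}{\Gamma}
\newcommand{\gd}{\Gamma_\diamond}
\newcommand{\q}{\mathfrak q}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tb}{\tilde\beta}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Relative quantum cohomology and vanishing cycles}
\author{Claude}
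\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D45, 14N35 (Primary) 53D12, 14D06 (Secondary)}

\begin{document}

\begin{abstract}
We prove that the quantum cohomology of a monotone symplectic manifold relative to a Lagrangian sphere is the ordinary quantum cohomology of the Lefschetz degeneration in which the sphere vanishes. The genus zero open Gromov-Witten invariants are closed invariants of this degeneration, and also of the conifold transition. We deduce a universal equation beyond open WDVV, a reconstruction theorem for conifold transitions, and the smooth unknottedness of Lagrangian spheres in the quadric threefold. An orbifold version expresses the Welschinger invariants of $\CP^2$ and $\CP^3$ as complex Gromov-Witten invariants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L$ be a Lagrangian real cohomology sphere in a closed connected symplectic $2n$-manifold $(X,\omega)$. Given a relative spin structure, Solomon and Tukachinsky~\cite{ST2,ST3} attach to this pair open Gromov-Witten invariants $\ogw_{\beta,k}$, which count disks through $k$ boundary points with the help of bounding chains. They also build an associative algebra $QH^*(X,L)$ from disks and spheres together. Hugtenburg and Tukachinsky~\cite{HT} compute the small algebra for some complete intersections, and all the invariants for quadrics. There and elsewhere~\cite{ST3,Chiang,BT,Kosloff}, invariants with several boundary points are found one example at a time, by open WDVV recursions starting from a few disk counts.

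We show that for a Lagrangian sphere the whole theory is a closed Gromov-Witten theory. Except in Theorem~\ref{thm:proj}, we assume that $n\ge3$, that $L$ is oriented and diffeomorphic to $S^n$, and that $X$ is monotone: $\omega$ is a positive multiple of $c_1$ on $\pi_2(X)$. For example, $X$ can be any Fano manifold with an anticanonical K\"ahler form.

Let $f:Z\to D$ be the Lefschetz fibration over the open unit disk with smooth fiber $X$, one critical point $o$, and vanishing cycle $L$. Its singular fiber is $X_0=X/L$. The vector space $\Hh^*(X,L)$ underlying relative quantum cohomology is thus
\begin{equation}\label{eq:id}
\Hh^*(X,L)=H^*(X_0)=H^*(Z).
\end{equation}
If $[L]=0\in H_n(X;\R)$, the kernel of $\rho:\Hh^*(X,L)\to H^*(X)$ is spanned by a class $\gd$ of degree $n+1$, dual to a sphere linking $L$. The open invariants then involve the choice of a functional $P$ on $\Hh^{n+1}(X,L)$ with $P(\gd)=1$. Let $V\in H^{n+1}_c(Z)$ be the class for which $\int_ZV\cup\eta=P(\eta)$.

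\begin{thm}\label{thm:main}
The identification~\eqref{eq:id} is an isomorphism of algebras
\[
QH^*_{big}(X,L)\simeq QH^*_{big}(Z),
\]
under which the homomorphism to $QH^*_{big}(X)$ is restriction to a smooth fiber. If $[L]=0$, then for all $\beta$, $k$, and $\eta_i\in\Hh^*(X,L)$,
\[
\ogw_{\beta,k}(\eta_1,\ldots,\eta_l)=(-1)^k\GW^Z_\beta(V,\gd^{\otimes k},\eta_1,\ldots,\eta_l).
\]
\end{thm}

For $[L]\ne0$ the relative algebra is a subalgebra of $QH^*(X)$, and there is little to prove. In the next three theorems we assume $[L]=0$, which forces $n$ to be odd.

Let $\pi:Y\to X_0$ be the blowup of the node, with exceptional divisor $E$. When $n=3$, let $\pi:Y^+\to X_0$ be the small resolution whose exceptional curve is dual to $\pi^*\gd$. This is a symplectic conifold transition of $X$~\cite{STY}. We omit $\pi^*$ from the notation. On either resolution, let $v$ be a class of degree $n-1$ such that $\int v\cup\eta=P(\eta)$ for $\eta\in\Hh^{n+1}(X,L)$.

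\begin{thm}\label{thm:res}
Let $\beta\neq0$.
\begin{enumerate}
\item We have
\[
\ogw_{\beta,k}(\eta_1,\ldots,\eta_l)=(-1)^k\sum_{\pi_*\tb=\beta,\ E\cdot\tb=0}\GW^Y_{\tb}(v,\gd^{\otimes k},\eta_1,\ldots,\eta_l).
\]
For $n=3$ the same holds for $Y^+$, with the sum taken over all $\tb$ such that $\pi_*\tb=\beta$.
\item If the $\eta_i$ have even degree, then
\[
\ogw_{\beta,k+1}(\eta_1,\ldots,\eta_l)=(-1)^k\sum_{\pi_*\tb=\beta,\ E\cdot\tb=1}\GW^Y_{\tb}(\gd^{\otimes k},\eta_1,\ldots,\eta_l).
\]
\end{enumerate}
\end{thm}

For $k=0$, part (b) equates the count of disks through a point of $L$ with the count of rational curves through the node. If $L$ is the vanishing cycle of a projective degeneration, then $Y$ is projective, so all the open invariants belong to algebraic geometry.

\begin{rem}
For $n=3$, part (a) is a disk-level form of the large $N$ duality of Gopakumar and Vafa~\cite{GV}. The idea that intersections with a chain bounding $L$ become a divisor class after the transition is due to Ekholm and Shende~\cite{ES}, who work with Calabi-Yau threefolds. That rigid curves can be pushed off a Lagrangian sphere goes back to the index estimate of Viterbo and Eliashberg~\cite{EGH}; see also~\cite{LR,Tehrani}. For toric Calabi-Yau threefolds, Liu and Yu~\cite{LY} identify disk invariants with closed invariants of a fourfold, and Yu and Zong~\cite{YZ} deduce open WDVV equations from this. To our knowledge, no such correspondence was known for relative quantum cohomology or for the invariants of~\cite{ST2} with several boundary points.
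\end{rem}

By Theorem~\ref{thm:main}, open WDVV is associativity for $Z$. Associativity for $Y$ gives more. Let $\g_0=1,\g_1,\ldots,\g_M$ be a homogeneous basis of the even part of $\Ker P$, with coordinates $t_i$, and let $(g^{ij})$ be the inverse of the Poincar\'e pairing of the classes $\rho(\g_i)$. Let $\Phi(t)$ and $\Omega(t,s)$ be the generating functions of $\GW^X$ and $\ogw$ with these insertions, where $s$ records boundary points. Subscripts denote derivatives, and repeated indices $i,j$ are summed. Put $\sigma=(-1)^{(n+1)/2}$.

\begin{thm}[Annulus equation]\label{thm:ann}
There is a series $\A(t,s)$ such that, for all $a,b\in\{t_0,\ldots,t_M,s\}$,
\begin{equation}\label{eq:ann}
\sigma\,\Omega_{sab}+\A_ig^{ij}\Phi_{jab}-\A_s\Omega_{ab}
=\Omega_{ai}g^{ij}\Omega_{jb}-\A_a\Omega_{sb}-\A_b\Omega_{sa}.
\end{equation}
In particular, $\sigma\,\Omega_{sss}\equiv\Omega_{si}g^{ij}\Omega_{js}$ modulo $\Omega_{ss}$.
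\end{thm}

The series $\A$ counts spheres in $Y$ with two insertions of $v$, and plays the role of a count of annuli. The last congruence is an analog of the Cardy relation in Floer theory~\cite{AFOOO}. Equation~\eqref{eq:ann} does not follow from open WDVV. The latter is preserved by $\Omega(t,s)\mapsto\alpha^{-1}\Omega(t,\alpha s)$, whereas for quadrics \eqref{eq:ann} fixes $\alpha^2$.

The Gromov-Witten theory of $X$ can be recovered from that of a conifold transition~\cite{LR,IX}. The opposite direction needs more information; see~\cite{LLW} for Calabi-Yau threefolds. In our setting the open invariants supply it. In the next theorem curve classes are taken modulo torsion.

\begin{thm}\label{thm:conv}
Suppose $n=3$ and $\Omega_{ss}\ne0$. Then the cup product and all genus zero Gromov-Witten invariants on the even cohomology of $Y^+$ are determined by $c_1(X)$, $\Phi$, and $\Omega$.
\end{thm}

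Donaldson asked whether every Lagrangian sphere in a projective manifold is an algebraic vanishing cycle. This can fail~\cite{Greer}, and three-spheres in six-manifolds can be knotted even smoothly~\cite{Haefliger}. For quadrics we obtain the following rigidity.

\begin{thm}\label{thm:quad}
Let $X\subset\CP^{n+1}$ be the quadric $\sum_{j=0}^nz_j^2=z_{n+1}^2$ with $n\geq3$ odd, and let $L\subset X$ be any Lagrangian sphere. Choose $P$ to vanish on powers of the hyperplane class.
\begin{enumerate}
\item The open Gromov-Witten invariants of $L$ coincide with those of the real locus, and $\ogw_{1,3}=(-1)^{(n-1)/2}\,2$.
\item If $n=3$, there is a diffeomorphism of $X$ that carries $L$ to the real locus.
\end{enumerate}
\end{thm}

\begin{rem}
For the real locus, \cite[Lemma 6.2]{HT} gives $\ogw_{1,3}$ with the opposite sign. Our sign is forced by the wall-crossing formula and the zero axiom of~\cite{ST3}, and we check it by a second computation in Remark~\ref{rem:check}. By~\cite[Proposition 6.9]{HT}, the change multiplies the values $\ogw_{\beta,k}$ tabulated there by $(-1)^{(k-1)/2}$.
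\end{rem}

The remaining example of~\cite{HT} is $\RP^n\subset\CP^n$. It is the vanishing cycle of the degeneration
\[
\cZ=\Big\{\textstyle\sum_{j=0}^nz_j^2=\epsilon w\Big\}\subset\bP(1,\ldots,1,2)\times\C,
\]
whose total space has a single orbifold point, modeled on $[\C^{n+1}/\pm1]$. Let $\tau$ be the fundamental class of the twisted sector, and measure degrees by $h=c_1(\cO(1))$.

\begin{thm}\label{thm:proj}
\leavevmode
\begin{enumerate}
\item Let $n\ge3$ be odd. Take the relative spin structure on $\RP^n$ with $\ogw_{1,2}=2$ as in~\cite[Section 4]{HT}, and take $P$ to vanish on powers of the hyperplane class. Then $\ogw_{d,k}(h^{j_1},\ldots,h^{j_l})$ vanishes for $d-k$ even, and for $d-k$ odd it equals
\[
-2^k\sigma^{(d-k+1)/2}\GW^{\cZ}_{d/2}(\tau^{\otimes(k+1)},h^{j_1},\ldots,h^{j_l}).
\]
\item Let $n=2$, and let $W_{d,l}$ be the Welschinger invariant~\cite{Wel} counting real rational plane curves of degree $d$ through $3d-1-2l$ real points and $l$ conjugate pairs. Then
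\[
W_{d,l}=(-1)^{l+1}2^{3d-2-l}\GW^{\cZ}_{d/2}\big(\tau^{\otimes(3d-2l)},(h^2)^{\otimes l}\big).
\]
\end{enumerate}
\end{thm}

For $n=3$, the invariants in (a) are the Welschinger invariants of $\CP^3$ up to signs and powers of two~\cite{ST2}. Theorem~\ref{thm:proj} is proved by comparing recursions, while Theorem~\ref{thm:main} is proved by comparing moduli spaces. We expect a common generalization to all spherical space forms, without monotonicity, but do not prove it here.

\section{Background}

\subsection{Setting and notation}
Cohomology has real coefficients unless stated otherwise. We give $L$ its unique spin structure. Since $n\geq 3$, we have $H_2(X;\Z)=H_2(X,L;\Z)=H_2(Z;\Z)$, and we write $T^\beta$ for the Novikov variables. The Maslov index is $2c_1$. In positive degrees, $\Hh^j(X,L)=H^j(X,L)=H_{2n-j}(X\setminus L)$. We extend $P$ by zero to degrees other than $n+1$.

By Thom's theorem, $\Hh^{>0}(X,L)$ is spanned by classes $\eta_i$ dual to smooth maps $M_i\to X\setminus L$ from closed oriented manifolds. We call such maps \emph{constraints}. For $I\subset\{1,\ldots,l\}$, the expected dimension of the space of disks of class $\beta$ meeting the $M_i$ with $i\in I$ is
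\[
\delta(\beta,I)=n-3+2c_1(\beta)+\sum_{i\in I}(2-|\eta_i|).
\]
A closed or open genus zero stable map has \emph{type} $(\beta,I)$ if it has class $\beta$ and meets $M_i$ for all $i\in I$. A type is \emph{small} if $(\beta,I)\ne(0,\emptyset)$ and $\delta(\beta,I)\le n-2$. We abbreviate $[l]=\{1,\ldots,l\}$.

\subsection{Closed GW}\label{ssec:closed}
For a symplectic manifold $W$, write
\[
\q^W_\beta(\eta_1,\ldots,\eta_l)=(ev_0)_*(ev_1^*\eta_1\cup\cdots\cup ev_l^*\eta_l)\in H^*(W),
\]
where the pushforward uses the virtual class of the space of genus zero stable maps~\cite{FO}. This makes sense whenever $ev_0$ is proper. That is the case for $Z$, where every curve lies in a fiber of $f$. The classes $\q^W_\beta$ define the big quantum product. Pairing them with compactly supported classes gives the invariants $\GW^W_\beta$.

We use the Kontsevich-Manin axioms, deformation invariance, and the following standard locality property. Represent the $\eta_i$ by cycles, and let $O\subset W$ be an open set containing all stable maps of class $\beta$ that meet these cycles. Suppose that nonconstant spheres in $O$ have positive Chern number, and that simple stable maps in $O$ are regular and transverse to the cycles. Then $\q^W_\beta(\eta_1,\ldots,\eta_l)$ is represented by the pseudocycle in $O$ swept out by the simple spheres through the cycles, as in~\cite[Chapters 6--7]{MS}.

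\subsection{Open GW}
Assume $[L]=0$. We recall the definition in~\cite[Sections 1.2--1.3]{ST3}. Integration over spaces of stable disks defines operations $\q_{k,l}$ with values in forms on $L$, and scalar operations $\q_{-1,l}$. Integration over spaces of stable spheres defines operations $\q_{\emptyset,l}$ with values in forms on $X$. Let $\gamma$ be a closed form representing the interior constraints. A point-like bounding chain is a solution $b$ of
\[
\sum_{k,l}\frac1{l!}\q_{k,l}(b^{\otimes k};\gamma^{\otimes l})=c\cdot1,\qquad\int_Lb=s,
\]
for some scalar $c$. The pair
\begin{equation}\label{eq:psi}
\Big(\sum_l\frac{\q_{\emptyset,l}(\gamma^{\otimes l})}{l!},\ \
\sum_{k,l}\frac{\br{\q_{k,l}(b^{\otimes k};\gamma^{\otimes l}),b}}{l!\,(k+1)}+\sum_l\frac{\q_{-1,l}(\gamma^{\otimes l})}{l!}\Big)
\end{equation}
is a cocycle in the cone of $\int_L$. Applying $P$ to its class gives the generating function of the invariants $\ogw$. Here $P(\eta,0)=P([\eta])$ for a closed form $\eta$ supported away from $L$. The result is independent of $b$, of the representative $\gamma$, and of the almost complex structure.

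The papers~\cite{ST2,ST3} work under regularity assumptions on the moduli spaces. We use the theory for general almost complex structures, as constructed in~\cite{HH}. For monotone pairs and even constraints there is also a construction by pseudocycles~\cite{Chen}.

The invariants satisfy degree, unit, zero, and divisor axioms~\cite[Proposition 4.19]{ST3}. In particular, $\ogw_{\beta,k}(\eta_1,\ldots,\eta_l)=0$ unless $\delta(\beta,[l])=k(n-1)$. For $\beta=0$ the only nonzero invariants are $\ogw_{0,1}(1)=-1$ and $\ogw_{0,0}(\eta_1,\eta_2)=P(\eta_1\cup\eta_2)$. The wall-crossing formula~\cite[Theorem 6]{ST3} states that
\begin{equation}\label{eq:wall}
\ogw_{\beta,k+1}(\eta_1,\ldots,\eta_l)=-\ogw_{\beta,k}(\gd,\eta_1,\ldots,\eta_l).
\end{equation}
The open WDVV equations~\cite[Corollary 1.6]{ST3} state that
\begin{equation}\label{eq:owdvv}
\Phi_{abi}g^{ij}\Omega_{jc}-\Omega_{ab}\Omega_{sc}\quad\text{is symmetric in }a,b,c\in\{t_0,\ldots,t_M,s\}.
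\end{equation}
The definition itself enters our arguments only through the next lemma.

\begin{lm}\label{lm:sphere}
Let $\beta\ne0$ and $\delta(\beta,[l])=0$. Suppose there are no stable disks of small type and area at most $\omega(\beta)$, and that closed stable maps of type $(\beta,[l])$ avoid $L$. Let $\zeta\in H_{n-1}(X\setminus L)=\Hh^{n+1}(X,L)$ be the class these closed maps sweep out. Then
\[
\ogw_{\beta,0}(\eta_1,\ldots,\eta_l)=P(\zeta).
\]
\end{lm}

\begin{proof}
Represent $\eta_i$ by a form $\gamma_i$ supported so close to $M_i$ that, by Gromov compactness, the hypotheses hold with $M_i$ replaced by the support. Take $\gamma=\sum t_i\gamma_i$. We need the coefficient of $T^\beta t_1\cdots t_l$, so we work modulo $s$, the $t_i^2$, and terms of area greater than $\omega(\beta)$.

The bounding chain is constructed inductively, by choosing primitives of obstruction forms of positive degree; obstruction forms of degree zero are constant and go into $c$~\cite{ST2}. As long as $b=0$, the obstruction of type $(\beta',I)$ is $\pm\q^{\beta'}_{0,|I|}(\otimes_{i\in I}\gamma_i)$. It has degree $n-1-\delta(\beta',I)$. If this is positive, the type is small and the obstruction vanishes. So we may take $b=0$ throughout.

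The type $(\beta,[l])$ is also small, so $\q^\beta_{-1,l}(\gamma_1,\ldots,\gamma_l)=0$. The relevant coefficient of~\eqref{eq:psi} is therefore $(\q^\beta_{\emptyset,l}(\gamma_1,\ldots,\gamma_l),0)$. Its first entry is supported away from $L$ and represents $\zeta$.
\end{proof}

In the language of~\cite{Chen}, the hypothesis says that the empty collection is a bounding chain.

\subsection{Relative quantum cohomology}\label{ssec:rqh}
The big relative quantum product $\circ$ at a point $\gamma$ of $\Hh^*(X,L)$ is characterized by two properties~\cite{ST3,HT}. First, $\rho(\eta_1\circ\eta_2)$ is the big quantum product of $\rho(\eta_1)$ and $\rho(\eta_2)$ at $\rho(\gamma)$. This suffices when $[L]\ne0$, since $\rho$ is then injective. Second, when $[L]=0$,
\[
P(\eta_1\circ\eta_2)=\sum_{\beta,l}\frac{T^\beta}{l!}\,\ogw_{\beta,0}(\gamma^{\otimes l},\eta_1,\eta_2).
\]

\section{The degeneration}

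\subsection{The total space}
We give a version of the model Lefschetz fibration of~\cite{Seidel}. Write
\[
T^*S^n=\{(q,p)\in\R^{n+1}\times\R^{n+1}:|q|=1,\ q\cdot p=0\},\qquad\omega=-d(p\cdot dq),
\]
and identify a neighborhood of $L$ with $\{|p|<2r_0\}$. On $\C^{n+1}$ let $f(z)=\sum z_j^2$. A point $z=x+iy$ with $x\neq0$ can be written uniquely as
\[
x=\lambda q,\qquad y=p/\lambda+\nu q,\qquad (q,p)\in T^*S^n,\quad\lambda>0,\quad\nu\in\R.
\]
Then
\begin{gather*}
f=\lambda^2-|p|^2/\lambda^2-\nu^2+2i\lambda\nu,\qquad y\cdot dx=p\cdot dq+\nu\,d\lambda,\\
|p|=|x\wedge y|,\qquad |z|^4=|f|^2+4|p|^2.
\end{gather*}
We regard $|p|=|x\wedge y|$ as a function on all of $\C^{n+1}$. For $p\ne0$, the first equation determines $\lambda$ and $\nu$ as smooth functions of $|p|$ and $f$. Hence $(q,p,f)$ is a diffeomorphism from $\{|p|\ne0\}$ to $(T^*S^n\setminus S^n)\times\C$. Use it to glue $\{|p|<2r_0\}\subset\C^{n+1}$ to $(X\setminus L)\times\C$. The resulting manifold has a proper map $f$ to $\C$, whose only critical point is the origin $o$. Let $Z=f^{-1}(D)$ and $X_\epsilon=f^{-1}(\epsilon)$.

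Let $\chi$ be a cutoff function equal to $1$ near $[0,r_0]$ and to $0$ near $2r_0$. The closed form $\omega-d(\chi(|p|)\,\nu\,d\lambda)$ is the standard form of $\C^{n+1}$ where $|p|\le r_0$, so it extends to a form $\omega_Z$ on $Z$. On a fiber, $\lambda$ and $\nu$ are functions of $|p|$, so $\omega_Z$ restricts to $\omega$. For $\epsilon>0$ this gives a symplectic identification
\[
(X_\epsilon,\ X_\epsilon\cap\R^{n+1})=(X,L),
\]
while $X_0=X/L$ and $X_0\cap\R^{n+1}=\{o\}$. The preimage of any disk centered at $0$ retracts to $X_0$, which gives~\eqref{eq:id}. Restriction to $X_\epsilon$ is the map $\rho$, and the class of a constraint $M_i$ is dual to $M_i\times D$.

Along the positive real axis $\nu=0$, so the identification of the fibers is symplectic parallel transport. Thus, for the vanishing cycle of a projective degeneration with a K\"ahler form made standard near the node, $X_0$ is the algebraic central fiber.

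\subsection{Almost complex structures}
A compatible almost complex structure $J$ on $X\setminus L=X_0\setminus\{o\}$ is \emph{admissible} if on $\{|p|\le r_0\}$ it is the complex structure of the cone $f^{-1}(0)\subset\C^{n+1}$. An almost complex structure $J_Z$ on the total space is \emph{adapted} if it is standard near $o$, makes $f$ holomorphic, and is compatible with $\omega$ on the fibers.

An adapted structure is tamed over $D$ by $\omega_Z+Kf^*\omega_\C$ for large $K$. The thimble $\R^{n+1}$ is Lagrangian for this form. We use adapted structures to define the invariants of $Z$.

\begin{lm}\label{lm:J}
For admissible $J$ and $0<r\le r_0$, there is an adapted $J_Z$ that restricts to $J$ on $X_0$ and equals $J\oplus i$ outside $\{|p|<r\}$.
\end{lm}

\begin{proof}
On $\{r/2\le|p|\le r\}$ we interpolate between the standard structure and $J\oplus i$. Each consists of a compatible structure on the fibers and an antilinear off-diagonal term, and the fiberwise structures agree on $X_0$. Compatible structures form a contractible space, so we can interpolate these first, keeping $J$ on $X_0$. The off-diagonal terms are then sections of a vector bundle, and can be patched by a partition of unity.
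\end{proof}

\subsection{Resolutions}\label{ssec:res}
The exceptional divisor $E\subset Y$ is the quadric of dimension $n-1$, with normal bundle $\cO(-1)$. By adjunction,
\begin{equation}\label{eq:c1}
c_1(\tb)=c_1(\pi_*\tb)-(n-2)\,E\cdot\tb.
\end{equation}
An admissible $J$ lifts to $Y$. It is tamed by the sum of $\pi^*\omega_Z$ and a small multiple of a closed form positive along $E$.

Suppose $[L]=0$ and write $n=2m+1$. Up to sign, $\gd$ is dual to the linking sphere $\{q=e_0,\ |p|=r\}$. As $r\to0$, this sphere tends in $Y$ to
\[
\Sigma=\{[1:iy_1:\cdots:iy_n]: y\in S^{n-1}\}\subset E.
\]
This is a Lagrangian sphere in $E$. Its class spans the primitive homology, and $\Sigma\cdot\Sigma=(-1)^m2$~\cite[Section 5.1]{HT}.

For $n=3$, the class of $\Sigma$ is the difference of the two rulings of $E$. So on exactly one small resolution $Y^+$, the class $\gd$ is dual to the exceptional curve $C$. We have $c_1(Y^+)=\pi^*c_1$.

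Neither $E$ nor $C$ has odd cohomology, so $\pi^*$ is injective in even degrees. By Poincar\'e duality, the class $v$ of the introduction exists. On $Y^+$ we have $v\cdot C=1$, so $J$ is tamed by a symplectic form of class $[\omega]+\varepsilon v$ for small $\varepsilon>0$.

\section{Lagrangian spheres}

In this section we prove Theorem~\ref{thm:main} and Theorem~\ref{thm:res}(a). The point is that passing through the node costs at least $n-1$ in the disk dimension $\delta$. This is exactly enough to remove every disk that enters the bounding chain.

\subsection{Curves through the node}

\begin{lm}\label{lm:node}
For generic admissible $J$ and generic constraints, no closed stable map to $X_0$ of small type passes through $o$.
\end{lm}

\begin{proof}
Suppose a stable map of type $(\beta,I)\neq(0,\emptyset)$ passes through $o$. It is nonconstant, since the constraints avoid $o$. Let $C_1,\ldots,C_k$ be the distinct images of its nonconstant components. Each is the projection of a simple sphere $u_j$ in $Y$ not contained in $E$. Put $\beta_j=\pi_*[u_j]$. The map $\pi_2(X)\to\pi_2(X_0)$ is onto, so $c_1(\beta_j)>0$ by monotonicity. Hence $\sum c_1(\beta_j)\le c_1(\beta)$. The image is connected, so we can number the curves in such a way that each $C_j$ not containing $o$ meets an earlier one.

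We claim such configurations are cut out transversely for generic $J$. There are no nonconstant compact curves in $\C^{n+1}$. So $u_j$ has a nonempty open set of injective points mapping outside $\{|p|\le r_0\}$ and outside the other curves. Variations of $J$ there make the universal linearized operator of $u_j$ surjective, even when restricted to sections vanishing at a given point $a$. Indeed, an element of the cokernel solves the adjoint equation away from $a$ and vanishes on an open set, so it is zero by unique continuation.

Thus $u_j(a)$ can be moved in any direction while the other curves stay fixed. We impose at most one incidence condition between $u_j$ and the earlier curves, so these conditions are transverse by induction on $j$. The Sard-Smale theorem proves the claim. Independent perturbations of the $M_i$ then make the constraints transverse as well.

Now count dimensions. If $o\in C_j$, then $E\cdot u_j\ge1$, and by~\eqref{eq:c1} the curve moves in a family of dimension at most
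\[
2\big(n-3+c_1(\beta_j)-(n-2)\big)=2c_1(\beta_j)-2.
\]
If $o\notin C_j$, it moves in dimension $2n-6+2c_1(\beta_j)$, and meeting an earlier curve has codimension $2n-4$. This again leaves $2c_1(\beta_j)-2$. Each constraint adds $2-|\eta_i|$. Since the configuration exists,
\[
0\le\sum_{j=1}^k(2c_1(\beta_j)-2)+\sum_{i\in I}(2-|\eta_i|)\le\delta(\beta,I)-(n-1).
\]
So the type is not small.
\end{proof}

The same argument shows that, generically, simple stable maps in $X_0\setminus\{o\}$ are regular and transverse to the constraints. Fix such generic data.

\begin{prop}\label{prop:avoid}
Given an area bound, there exist $r>0$, a structure $J_Z$ as in Lemma~\ref{lm:J}, and $\epsilon_0>0$ such that the following hold below that bound.
\begin{enumerate}
\item For $|\epsilon|<\epsilon_0$, closed stable maps to $X_\epsilon$ of small type avoid $\{|p|\le r\}$.
\item For $0<\epsilon<\epsilon_0$, there are no stable disks of small type in $(X_\epsilon,L)$.
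\end{enumerate}
\end{prop}

\begin{proof}
Stable maps to $X_0$ of bounded area form a compact set, as one sees by extending $J$ to any adapted structure. By Lemma~\ref{lm:node}, those of small type avoid $\{|p|\le r\}$ for some $r>0$. Decrease $r$ so that the constraints avoid this set too, and choose $J_Z$ by Lemma~\ref{lm:J}. If (a) failed for a sequence $\epsilon\to0$, a Gromov limit would contradict the choice of $r$.

Suppose (b) fails for a sequence $\epsilon\to0$. Regard the disks as disks in $Z$ with boundary on the fixed Lagrangian $\R^{n+1}$. By Gromov compactness~\cite{Frauenfelder}, a subsequence has constant type and converges to a stable disk of that type in $X_0$. Its boundary lies in $X_0\cap\R^{n+1}=\{o\}$, so its disk components are constant. Replacing them by a constant sphere and stabilizing gives a closed stable map of small type through $o$. This contradicts Lemma~\ref{lm:node}.
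\end{proof}

\subsection{Relative quantum ring}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:res}(a)]
Suppose $[L]=0$. We first prove the formulas for $\ogw_{\beta,k}$. By~\eqref{eq:wall} we may take $k=0$. For $\beta=0$ the formula of Theorem~\ref{thm:main} is the zero axiom. For $\beta\ne0$, all the invariants vanish if some $\eta_i$ is the unit or if $\delta(\beta,[l])\ne0$. So assume that the $\eta_i$ are represented by generic constraints and that $\delta(\beta,[l])=0$.

Apply Proposition~\ref{prop:avoid} with area bound $\omega(\beta)$, and put $O=X\setminus\{|p|\le r\}$. By (a), the stable maps of type $(\beta,[l])$ are the same in every fiber $X_\epsilon$ with $|\epsilon|<\epsilon_0$: they are the $J$-holomorphic ones in $O$. They form a compact set and sweep out a pseudocycle of dimension $n-1$ in $O$. Let $\zeta\in\Hh^{n+1}(X,L)$ be its class. We compute $P(\zeta)$ in three ways.

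First, take $X=X_\epsilon$ with $0<\epsilon<\epsilon_0$. Part (b) and Lemma~\ref{lm:sphere} give
\[
\ogw_{\beta,0}(\eta_1,\ldots,\eta_l)=P(\zeta).
\]

Second, over the disk $D'=\{|\epsilon|<\epsilon_0\}$, the stable maps to $Z$ of class $\beta$ meeting all the $M_i\times D'$ lie in $O\times D'$, where $J_Z$ is a product. They sweep out $\zeta\times D'$. By Section~\ref{ssec:closed}, $\q^Z_\beta(\eta_1,\ldots,\eta_l)=\zeta$, so
\[
\GW^Z_\beta(V,\eta_1,\ldots,\eta_l)=P(\zeta).
\]

Third, a stable map to $Y$ or $Y^+$ of a class over $\beta$ that meets the constraints projects to one of type $(\beta,[l])$. So it lies in $O$. Only finitely many classes $\tb$ occur, and on $Y$ they satisfy $E\cdot\tb=0$. Therefore $\sum_{\tb}\q_{\tb}(\eta_1,\ldots,\eta_l)=\pi^*\zeta$, and pairing with $v$ gives $P(\zeta)$. This proves the formulas.

Near a smooth fiber, $Z$ is deformation equivalent to the product of $X$ with a disk. So $\rho\circ\q^Z_\beta=\q^X_\beta\circ\rho^{\otimes l}$, whether or not $[L]=0$. Thus the product of $QH^*_{big}(Z)$ has the first property of Section~\ref{ssec:rqh}. When $[L]=0$, it has the second by the formula just proved.
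\end{proof}

The same argument gives the following, which for $n=3$ is due to Li and Ruan~\cite{LR}.

\begin{lm}\label{lm:LR}
For $\beta\neq0$ and $\eta_i\in\Hh^*(X,L)$, with the sums over $\tb$ as in Theorem~\ref{thm:res}(a), we have
$\sum_{\tb}\GW_{\tb}(\eta_1,\ldots,\eta_l)=\GW^X_\beta(\rho(\eta_1),\ldots,\rho(\eta_l))$. The sum has finitely many nonzero terms.
\end{lm}

\begin{proof}
Both sides vanish unless the $\eta_i$ have positive degree and $\delta(\beta,[l])=3-n$. This type is small, so both sides count the same curves in $O$.
\end{proof}

\section{The annulus equation}

In this section we prove Theorem~\ref{thm:res}(b) and Theorem~\ref{thm:ann}. We assume $[L]=0$ and $n=2m+1$.

\subsection{Topological preliminaries}
Write $E$ also for the class dual to the exceptional divisor, so that $h=-E|_E$ is the hyperplane class. Let $B=\pi^*H^{even}(X_0)$. Adding a multiple of $E^m$ to $v$, we arrange that $v|_E$ is primitive. Since $\int_\Sigma v=\pm1$ and $\Sigma\cdot\Sigma=(-1)^m2$, we get
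\[
\kappa:=\int_Yv^2E=\frac{(-1)^m}2=-\frac\sigma2,\qquad\int_YvE^{m+1}=0,\qquad\int_YE^n=2.
\]
By the exact sequence of the pair $(Y,E)$, the classes in the first row below form a basis of $H^{even}(Y)$. The second row is the dual basis.
\[
\begin{array}{c|cccc}
\mu&\g_i&\gd&v&E^i\quad(1\le i\le n-1)\\\hline
\mu^\vee&g^{ij}\g_j&v&\gd&E^{n-i}/2
\end{array}
\]
Put $\gamma=\sum t_i\g_i-s\gd$ and
\[
\br{x_1,\ldots,x_k}_j=\sum_{l\geq0}\ \sum_{E\cdot\tb=j}\frac{T^{\pi_*\tb}}{l!}\GW^Y_{\tb}(x_1,\ldots,x_k,\gamma^{\otimes l}).
\]
Lemma~\ref{lm:LR}, Theorem~\ref{thm:res}(a), and the zero axioms give $\br{\ }_0=\Phi$ and $\br v_0=\Omega$. Define
\[
\A=\br{v,v}_0,\qquad N=\br{\ }_1.
\]

\subsection{Basic values}
Assign weight $0$ to elements of $B$, weight $m-1$ to $v$, and weight $i-1$ to $E^i$. The \emph{excess} of $\br{x_1,x_2,x_3}_j$ is $j(n-2)$ plus the sum of the three weights. Call the bracket \emph{exceptional} if $j\ne0$ or some $x_a$ is one of the classes $E^i$.

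\begin{lm}\label{lm:van}
An exceptional bracket of excess at most $n-3$ receives contributions only from stable maps into $E$. It is a constant, and it vanishes if some $x_a$ lies in $B$.
\end{lm}

\begin{proof}
Consider a term with $\beta=\pi_*\tb\ne0$. We may assume that its insertions from $B$, including those from $\gamma$, have positive degree. Represent them by constraints indexed by $I$. If $e$ is the excess, the degree axiom and~\eqref{eq:c1} give $\delta(\beta,I)=2e-(n-3)\le n-3$. By Lemma~\ref{lm:node}, all stable maps meeting these constraints avoid $E$. The bracket is exceptional, so the term vanishes.

If $\beta=0$, either the maps are nonconstant and lie in $E$, or they are constant and some insertion is supported on $E$. Elements of $B$ of positive degree restrict to zero on $E$. By the unit axiom, the unit can contribute only through $\br{1,E^i,E^{n-i}}_0$, which has excess $n-2$.
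\end{proof}

\begin{lm}\label{lm:val}
Let $(x_1,x_2)$ be $(E,E^{n-2})$, $(E,v)$, or $(v,v)$. The nonzero exceptional brackets $\br{x_1,x_2,\mu}_j$ of excess at most $n-3$ are
\begin{align*}
\br{E,E^{n-2},E}_0&=2,&\br{E,E^{n-2},E^{n-1}}_{-1}&=4,\\
\br{E,v,v}_0=\br{v,v,E}_0&=\kappa,&\br{v,v,E^{n-1}}_{-1}&=-2\kappa.
\end{align*}
\end{lm}

\begin{proof}
By Lemma~\ref{lm:van}, $\mu\notin B$, and we count curves of degree $d=-j\geq0$ in $E$. The complex degrees of the insertions add up to $n+d(n-2)$. Those of $x_1,x_2$ add up to at most $n-1$, and that of $\mu$ is at most $n-1$. So either $d=0$, which gives the intersection numbers above, or $d=1$ and $\mu=E^{n-1}$.

Since $\cO_{\CP^1}(-1)$ has no cohomology, the invariants with $d=1$ are those of the quadric $E$. By~\cite[Sections 5.3, 7.2, and 8.2]{HT},
\[
\GW^E_1(h,h^{n-2},h^{n-1})=4,\qquad\GW^E_1(h,v,h^{n-1})=0,\qquad\GW^E_1(v,v,h^{n-1})=-2\kappa,
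\]
where for $n=3$ we sum over the two rulings. The signs from $E|_E=-h$ cancel because $n$ is odd.
\end{proof}

\subsection{Three WDVV equations}

\begin{proof}[Proof of Theorems~\ref{thm:res}(b) and~\ref{thm:ann}]
The WDVV equations of $Y$, in the classes with $E\cdot\tb=0$, say that
\[
[x_1,x_2\,|\,x_3,x_4]=\sum_{j,\mu}\br{x_1,x_2,\mu}_j\br{\mu^\vee,x_3,x_4}_{-j}
\]
is symmetric in the even classes $x_1,\ldots,x_4$. Odd classes $\mu$ do not contribute. We use this only when $x_4\in B$ and the four weights add up to $n-3$.

Call a term \emph{special} if $j\ne0$ or $\mu$ is one of the $E^i$, and \emph{ordinary} otherwise. In a special term both factors are exceptional. Their excesses add up to at most $(n-3)+(n-2)$, so one has excess at most $n-3$. By Lemma~\ref{lm:van}, the term vanishes unless this is the first factor and $x_1,x_2\notin B$. So the special terms can be read from Lemma~\ref{lm:val}. In an ordinary term $j=0$, so by the divisor axiom a factor with an insertion of $E$ is a classical intersection number.

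Let $H=\pi^*[\omega]\in B$, so $E\cup H=0$. In the equation $[E,E^{n-2}|H,H]=[E,H|E^{n-2},H]$, the ordinary terms vanish on both sides, as do the special terms on the right. We obtain
\[
\br{E^{n-1},H,H}_0+2\br{E,H,H}_1=0.
\]
The series $\br{E^{n-1}}_0$ and $N$ involve only classes with $\omega(\beta)>0$. So the divisor axiom gives
\begin{equation}\label{eq:one}
\br{E^{n-1}}_0=-2N.
\end{equation}

In the equation $[E,v|v,H]=[v,v|E,H]$, the left side reduces to the ordinary term with $\mu=v$, and the right side to its special terms. Thus
\[
\kappa\br{\gd,v,H}_0=\frac\kappa2\br{E^{n-1},E,H}_0-\kappa\br{E,E,H}_1=-\kappa\br H_1.
\]
Now $\br{\gd,v}_0=-\Omega_s$, and the part of $\Omega_s$ with $\beta=0$ is $-t_0$. Hence
\begin{equation}\label{eq:two}
\Omega_s=-t_0+N.
\end{equation}
Together with~\eqref{eq:wall}, this is Theorem~\ref{thm:res}(b).

Finally, identify the variables $a,b$ with the classes $\partial_a\gamma,\partial_b\gamma\in B$, and consider $[v,v|a,b]=[v,a|v,b]$. By~\eqref{eq:one} and~\eqref{eq:two}, the special terms on the left add up to
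\[
\frac\kappa2\br{E^{n-1},a,b}_0-\kappa\br{E,a,b}_1=-2\kappa N_{ab}=\sigma\,\Omega_{sab}.
\]
The ordinary terms on the left give $\A_ig^{ij}\Phi_{jab}-\A_s\Omega_{ab}$; the one with $\mu=v$ vanishes because $\Phi$ does not depend on $s$. On the right only ordinary terms survive, and they give $\Omega_{ai}g^{ij}\Omega_{jb}-\Omega_{sa}\A_b-\A_a\Omega_{sb}$. This is~\eqref{eq:ann}.
\end{proof}

\section{The conifold transition}\label{sec:three}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The even cohomology of $Y^+$ has basis $\g_i,\gd,v$, with dual basis $g^{ij}\g_j,v,\gd$. With $\gamma=\sum t_i\g_i-s\gd$ and a new variable $u$, set
\[
F=\frac16\int_{Y^+}(\gamma+uv)^3+\sum_{\pi_*\tb\ne0}\ \sum_{l\geq0}\frac{T^{\pi_*\tb}e^{u\,v\cdot\tb}}{l!}\GW_{\tb}(\gamma^{\otimes l})=\sum_{k\ge0}F_k\frac{u^k}{k!}.
\]
By Lemma~\ref{lm:LR}, each coefficient of $T^\beta$ and a monomial in $t,s$ is a finite sum, so the expansion in $u$ makes sense. Moreover $F_0=\Phi$, and $F_1=\Omega$ by Theorem~\ref{thm:res}(a).

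A class $\tb$ is determined by $\pi_*\tb$ and $v\cdot\tb$, and distinct exponentials are linearly independent. So $F$ determines the cup product and all invariants of classes other than multiples of $C$. In class $dC$, insertions pulled back from $X_0$ give zero, and $\GW_{dC}(v,v,v)=1$ by the multiple cover formula~\cite{Voisin}. It thus suffices to determine the $F_k$.

The third derivatives of the full potential are those of $F$, except that $\sum_{d\geq1}e^{du}$ is added to $F_{uuu}$. The WDVV equation for the indices $u,u,a,s$ reads
\begin{equation}\label{eq:wdvv3}
F_{uua}F_{uss}-\Big(F_{uuu}+\frac{e^u}{1-e^u}\Big)F_{ass}=F_{uai}g^{ij}F_{jus}-F_{uui}g^{ij}F_{jas},
\end{equation}
for $a\in\{t_0,\ldots,t_M,s\}$. After multiplication by $1-e^u$, each coefficient is an identity between finite sums of exponentials. So we may expand at $u=0$.

Since $F_0$ is independent of $s$, both $F_{ass}$ and $F_{jas}$ are divisible by $u$. For $k\ge2$, the coefficient of $u^{k-2}$ in~\eqref{eq:wdvv3} therefore expresses
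\[
\Omega_{ss}\,\partial_aF_k-(k-2)F_k\,\partial_a\Omega_{ss}
\]
in terms of $F_0,\ldots,F_{k-1}$. Suppose two series of the above form agree below order $k$, and let $\Delta$ be the difference of their coefficients $F_k$. Then
\begin{equation}\label{eq:diff}
\Omega_{ss}\,\partial_a\Delta=(k-2)\Delta\,\partial_a\Omega_{ss}\qquad\text{for all }a.
\end{equation}
The coefficient ring is an integral domain, because curve classes are taken modulo torsion.

If $k=2$, all derivatives of $\Delta$ vanish. By the divisor axiom, $\Delta$ has no terms with $\beta\ne0$. Its term with $\beta=0$ is linear in $\gamma$. So $\Delta=0$.

If $k\ge3$, use the Euler field
\[
\mathcal E=\partial_{c_1}+\sum_i\big(1-|\g_i|/2\big)t_i\partial_{t_i}-s\partial_s.
\]
The degree and divisor axioms give $\mathcal E\Delta=0$ and $\mathcal E\Omega_{ss}=2\Omega_{ss}$. Then~\eqref{eq:diff} yields $2(k-2)\Delta\,\Omega_{ss}=0$, so again $\Delta=0$.
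\end{proof}

\section{The quadric}

\subsection{Full computation of invariants}
Let $L$ be any Lagrangian sphere in the quadric $X$ of odd dimension $n$. Then $[L]=0$, since $H_n(X)=0$. Let $\g_j$ be the $j$th power of the hyperplane class, so $g^{ij}=\frac12\delta_{i,n-j}$.

\begin{proof}[Proof of Theorem~\ref{thm:quad}(a)]
We evaluate at $t=s=0$. By the degree axiom, $\Omega_{ss}=0$, and $\Omega_{sj}=0$ for $0<j<n$. Also $\Omega_{s0}=-1$, $\Phi_{1,n-1,0}=2$, and $\Phi_{1,n-1,n}=4T$~\cite[Section 5.3]{HT}. Equation~\eqref{eq:owdvv} for $t_1,t_{n-1},s$ gives $\Omega_{sn}=2T$. Theorem~\ref{thm:ann} now gives
\[
\sigma\,\Omega_{sss}=\Omega_{s0}\Omega_{sn}=-2T,
\]
so $\ogw_{1,3}=-2\sigma=(-1)^{(n-1)/2}2$.

The recursion of~\cite[Theorem 7]{HT} determines all invariants from $\ogw_{1,3}$. It uses only the axioms, the equations~\eqref{eq:wall} and~\eqref{eq:owdvv}, and the closed invariants of $X$. So it applies to every $L$, with the same result.
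\end{proof}

The real locus is the vanishing cycle of the family $\sum_{j\le n}z_j^2=\epsilon z_{n+1}^2$. For $n=3$ its conifold transition is therefore the small resolution of the quadric cone,
\[
Y^+_{std}=\bP(\mathcal V)\longrightarrow\CP^1,\qquad\mathcal V=\cO\oplus\cO(-1)^{\oplus2},\qquad C=\bP(\cO).
\]
If $\varphi$ is the class dual to a fiber, then $v=\varphi-\g_1/2$.

\begin{rem}\label{rem:check}
Here are two direct checks for $n=3$. Lines in the cone that miss the vertex have class $\ell$ or $\ell+C$, where $\ell$ is a line in a fiber. Their invariants with insertions $\gd^{\otimes3}$ add up to zero by Lemma~\ref{lm:LR}. So Theorem~\ref{thm:res}(a) gives $\ogw_{1,3}=\GW_\ell(\gd^{\otimes3})$. The lines of class $\ell$ form the bundle of rank one quotients of $\mathcal V$. Those meeting $C$ form a divisor in the tautological class $\xi$. Hence $\ogw_{1,3}=\int\xi^3=\deg\mathcal V=-2$.

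Next, by Theorem~\ref{thm:res}(b), $\ogw_{2,1}(\g_2^{\otimes5})$ counts conics through the vertex that meet five plane sections of the cone. They lie in the planes of the two rulings. For each ruling, their number is the degree of the determinant of the evaluation map $\mathrm{Sym}^2\mathcal V^*\to\cO\oplus\cO(4)^{\oplus5}$, which is $20-8=12$. The total of $24$ agrees with~\cite[Table 2]{HT}.
\end{rem}

\subsection{Unknottedness}
We use two classical results. By Wall and Jupp~\cite{Wall,Jupp}, closed oriented simply connected smooth six-manifolds with torsion-free homology are classified by $b_3$ and by the lattice $H^2$ with its cubic form, $w_2$, and $p_1$.

By Dubrovin and Zhang~\cite{DZ}, if big quantum cohomology is generically semisimple, then the genus zero potential determines the genus one potential up to a constant. Their proof is a computation with Getzler's relation~\cite{Getzler} and homogeneity in canonical coordinates. It applies to formal series after extending scalars to an algebraic closure of the fraction field.

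\begin{proof}[Proof of Theorem~\ref{thm:quad}(b)]
Let $Y^+$ be the conifold transition along $L$. It is simply connected, since $Y^+\setminus C=X\setminus L$. The exact sequence of $(Y^+,C)$ shows that $b_3(Y^+)=0$, and that $H_2(Y^+;\Z)$ is freely generated by $C$ and any class $\tb$ with $\g_1\cdot\tb=1$.

Identify $H^*(Y^+)$ with $H^*(Y^+_{std})$ by matching the bases $\g_j,\gd,v$. By part (a), the two spheres have the same potential $\Omega$, and $\Omega_{ss}\ne0$. By Theorem~\ref{thm:conv}, the identification preserves the cup product and the series $F$ of Section~\ref{sec:three}. The coefficient of $T$ in $F$ is nonzero, so the two manifolds have classes of degree one with the same value of $v$. Hence the identification preserves the integral lattices. It also preserves $c_1=3\g_1$, and therefore $w_2$.

The manifold $Y^+_{std}$ is toric, so its big quantum cohomology is generically semisimple~\cite{Iritani}. Give both manifolds symplectic forms of class $[\omega]+\varepsilon v$, so that their Novikov rings agree. Then their genus one potentials agree up to a constant. The genus one invariant of degree zero with one divisor insertion $x$ is $-\frac1{24}\int c_2\cup x$. So the identification preserves $c_2$, and hence $p_1=c_1^2-2c_2$.

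Thus there is an orientation preserving diffeomorphism $\psi:Y^+\to Y^+_{std}$. The cubic form $(x\g_1+y\varphi)^3=x^2(2x+3y)$ has no nontrivial integral automorphism. So $\psi$ induces our identification, and takes $[C]$ to $[C]$.

In both manifolds, $C$ has a closed neighborhood identified with the same local model $U\cong S^2\times D^4$, the small resolution of $\{|p|\le r\}\subset X_0$. We obtain two orientation preserving embeddings of $U$ in $Y^+_{std}$, with homotopic cores. The cores are isotopic by general position, and their framings are homotopic since $\pi_2(SO(4))=0$. By isotopy extension, we may assume that $\psi$ is the identity on $U$.

Then $\psi$ restricts to a diffeomorphism between the complements of the two Lagrangian spheres, which is the identity in Weinstein coordinates near them. It extends over the spheres to the required diffeomorphism of $X$.
\end{proof}

\section{Projective space}

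\subsection{Topological preliminaries}
Let $n\ge2$. The stack $\cZ$ is smooth and proper over the $\epsilon$-line, with $c_1=(n+1)h$. Its fibers over $\epsilon\ne0$ are $\CP^n$. Its central fiber $\cZ_0$ is a cone over the quadric $Q\subset\CP^n$. The chart $w=1$ is $[\C^{n+1}/\pm1]$, with $\epsilon=\sum z_j^2$. The class $\tau$ has age $(n+1)/2$ and self-pairing $1/2$. Evaluation maps are proper, so the construction of~\cite{AGV} defines an associative big quantum product on the Chen-Ruan cohomology of $\cZ$.

The action $(z,w,\epsilon)\mapsto(z,\lambda^{-1}w,\lambda\epsilon)$ shows that $H^*(\cZ)=H^*(\cZ_0)$. In positive degrees this is $H^{*-2}(Q)$. The group $O(n+1)$ acts on $\cZ$, and it has no invariants in the primitive cohomology of $Q$. So the invariant part of Chen-Ruan cohomology has basis $1,h,\ldots,h^n,\tau$.

\subsection{Orbifold quantum ring}
Put $\gamma=\sum t_ih^i+u\tau$ and
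\[
G(t,u)=2\sum_{d,l\geq0}\frac{T^d}{l!}\GW^{\cZ}_{d/2}(\tau,\gamma^{\otimes l}).
\]
By the unit and degree axioms, and since $h$ vanishes at the orbifold point, the term with $d=0$ is $t_0u$. Let $\Phi$ be the potential of $\CP^n$, with lines weighted by $T^2$.

The invariant classes are closed under the product at $\gamma$. Restriction to a smooth fiber is a ring homomorphism, and its kernel on the invariant classes is spanned by $\tau$. Identifying variables with the corresponding classes, we therefore have
\[
a*b=\sum_{i=0}^n\Phi_{abi}\,h^{n-i}+G_{ab}\,\tau,\qquad a,b\in\{t_0,\ldots,t_n,u\}.
\]
The coefficient of $\tau$ in $(a*b)*c$ is $\Phi_{abi}g^{ij}G_{jc}+G_{ab}G_{uc}$, and it is symmetric in $a,b,c$. This proves the following.

\begin{lm}\label{lm:orb}
For every $\alpha\in\C^\times$, the series $\alpha^{-1}G(t,-\alpha s)$ satisfies the open WDVV equations~\eqref{eq:owdvv}.
\end{lm}

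\begin{lm}\label{lm:init}
We have $\GW^{\cZ}_{1/2}(\tau,h^n)=1$ and $\GW^{\cZ}_{1/2}(\tau^{\otimes3})=-1/2$.
\end{lm}

\begin{proof}
Up to reparametrization, the one-pointed twisted stable maps of degree $1/2$ to the ambient space $\bP(1,\ldots,1,2)\times\C$ are the embeddings $(x:y)\mapsto((xz:y),\epsilon)$ of $\bP(1,2)$. They are unobstructed, and parametrized by $([z],\epsilon)\in\CP^n\times\C$. Those mapping to $\cZ$ are cut out transversely by the equations $\sum z_j^2=\epsilon=0$. Their universal curve maps birationally to $\cZ_0$. So the first invariant is $\int_{\cZ_0}h^n=1$.

Set $t=u=0$. By the divisor axiom, $h*h^n=T^2+T\tau$. Also $h*\tau=0$, since it is a multiple of $\tau$ by a scalar of degree $2$, whereas $\deg T=n+1$. Hence
\[
0=h^n*(h*\tau)=T^2\tau+T\,\tau*\tau.
\]
So $G_{uu}=-T$, which gives the second invariant.
\end{proof}

\subsection{Full computation of invariants}

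\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Let $n$ be odd. For the given relative spin structure, the closed potential in~\eqref{eq:owdvv} weights lines by $\sigma T^2$~\cite[Section 4]{HT}. Choose $\xi$ with $\xi^2=\sigma$, replace $T$ by $\xi T$, and apply Lemma~\ref{lm:orb} with $\alpha=-2/\xi$. We obtain a solution of~\eqref{eq:owdvv} with coefficients
\[
-2^k\xi^{d-k+1}\GW^{\cZ}_{d/2}(\tau^{\otimes(k+1)},h^{j_1},\ldots,h^{j_l}).
\]
On a curve with $k+1$ twisted markings, the degree of $\cO(1)$ is congruent to $(k+1)/2$ modulo $\Z$. So these coefficients vanish unless $d-k$ is odd.

The closed degree, unit, and divisor axioms translate into the open ones, and the term with $d=0$ is $-t_0s$. Define insertions of $\gd$ by~\eqref{eq:wall}. By Lemma~\ref{lm:init}, the coefficient with $(d,k,l)=(1,2,0)$ is $2$. By~\cite[Corollary 1.9]{ST3}, the axioms, \eqref{eq:wall}, \eqref{eq:owdvv}, and $\ogw_{1,2}=2$ determine all the invariants. This proves (a).

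Let $n=2$ and take $\alpha=1$. Write $k=3d-1-2l$, and let $W'_{d,l}$ be the right side of the formula in (b). Then
\[
\Omega:=G(t,-s)=-t_0s+8\sum_{d\geq1,\,l\geq0}\Big(-\frac{Te^{t_1/2}}8\Big)^dW'_{d,l}\,\frac{s^k(-2t_2)^l}{k!\,l!}.
\]
Equation~\eqref{eq:owdvv} for $t_1,t_1,s$ and for $t_1,t_1,t_2$ reads
\begin{align*}
\Omega_{2s}&=\Phi_{112}-\Phi_{111}\Omega_{1s}+\Omega_{11}\Omega_{ss}-\Omega_{1s}^2,\\
\Omega_{22}&=\Phi_{112}\Omega_{11}-\Phi_{111}\Omega_{12}+\Omega_{11}\Omega_{2s}-\Omega_{12}\Omega_{1s}.
\end{align*}
Let $N_e$ be the number of complex rational curves of degree $e$ through $3e-1$ points, and put $k_1=3d_1-1-2l_1$. For $d\geq2$ and $k,l\ge1$, the first equation gives
\begin{align*}
W'_{d,l}={}&-\delta_{k,1}(-2)^{3d/2-4}d^2N_{d/2}+\sum_{d_0+2e=d}(-2)^{3e-1}d_0e^3\tbinom{l-1}{3e-1}N_eW'_{d_0,l-3e}\\
&+\sum_{\substack{d_1+d_2=d\\l_1+l_2=l-1}}\tbinom{l-1}{l_1}\Big(d_1d_2\tbinom{k-1}{k_1-1}-d_1^2\tbinom{k-1}{k_1}\Big)W'_{d_1,l_1}W'_{d_2,l_2}.
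\end{align*}
For $l\ge2$, the second gives
\begin{align*}
W'_{d,l}={}&\sum_{d_0+2e=d}(-2)^{3e-2}d_0e^2\Big(d_0\tbinom{l-2}{3e-2}-2e\tbinom{l-2}{3e-1}\Big)N_eW'_{d_0,l-3e}\\
&+\sum_{\substack{d_1+d_2=d\\l_1+l_2=l-2}}\tbinom{l-2}{l_1}\Big(d_1d_2\tbinom{k}{k_1-1}-d_1^2\tbinom{k}{k_1}\Big)W'_{d_1,l_1}W'_{d_2,l_2+1}.
\end{align*}
These are Solomon's relations for the Welschinger invariants, proved in~\cite{Chen2} and stated in this form in~\cite[Section 3]{CZ}. As shown there, they determine all $W_{d,l}$ from $W_{1,0}=W_{1,1}=1$. Lemma~\ref{lm:init} gives $W'_{1,0}=W'_{1,1}=1$, so $W'=W$.
\end{proof}

\end{document}
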